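# Daboussi's theorem and Gowers uniformity along shifted primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the orthogonality theorems of Daboussi and Kátai from the integers to the shifted primes. One case of the main result is the following.

> **Theorem.** Let $h\ne0$ and let $\theta$ be irrational. Uniformly over multiplicative functions with $|f|\le1$,
> $$\sum_{p\le x}f(p+h)e(\theta p)=o(\pi(x)).$$

The main theorem allows any nilsequence in place of $e(\theta p)$. It gives Gowers uniformity of every order for the primes weighted by $f(p+h)$. Consequences include uniform distribution and ergodic theorems along the primes $p$ with $p+h$ in a level set of a multiplicative function, and Green–Tao asymptotics for primes with multiplicative conditions on $p+h$. For example, every large odd $N$ is a sum of three primes whose predecessors have no prime factor above $N^\varepsilon$.

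**Contents.** 1. Introduction. 2. Preliminaries. 3. Orthogonality along shifted primes. 4. Applications to uniform distribution and ergodic theory. 5. Applications to linear equations in primes.

## 1. Introduction

Let $\mathcal M$ be the set of multiplicative functions with $|f|\le1$, extended by zero to $n\le 0$, and put $e(t)=e^{2\pi it}$. Our starting point is a theorem of Daboussi.

**Theorem 1.1** ([DD]). *If $\theta$ is irrational and $f\in\mathcal M$, then $\sum_{n\le x}f(n)e(\theta n)=o(x)$.*

Kátai derived it from a general criterion.

**Theorem 1.2** ([Ka], see also [BSZ]). *Let $a$ be a bounded sequence with $\sum_{n\le x}a(pn)\overline{a(qn)}=o(x)$ for all distinct primes $p,q$. Then $\sum_{n\le x}f(n)a(n)=o(x)$, uniformly for $f\in\mathcal M$.*

Bergelson, Kułaga-Przymus, Lemańczyk and Richter [BKLR] extended the criterion to level sets of multiplicative functions, and deduced uniform distribution and ergodic theorems along those sets. Frantzikinakis and Host [FH] extended Theorem 1.1 to nilsequences.

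This paper treats the corresponding problem on the shifted primes $p+h$. (I recall the analogue of Theorem 1.1 being proposed by Kátai, but have not been able to trace the reference.) Here Kátai's argument leads to correlations of two primes, which are out of reach.

Even without an oscillating factor, such sums were understood only in 2026. OpenAI [OA] introduced a determinant graph to prove the Poisson–Dirichlet law for $p-1$. Lü, Wang and Wu [LWW] used it to show that $\sum_{p\le x}\mu(p+2)=o(\pi(x))$, and Lichtman [Li] obtained a rate. The result closest to ours is due to Hughes. Let $P^-(n)$ and $P^+(n)$ be the least and greatest prime factors of $n$, and put
$$V(z)=\prod_{p\le z}(1-1/p),\qquad \nu_z(n)=V(z)^{-1}\mathbf 1_{P^-(n)>z}.$$

**Theorem 1.3** ([Hu, Theorem 3]). *There is $B_0$ such that, for fixed $h\neq0$ and $\varepsilon>0$, all $f\in\mathcal M$ and $(\log x)^{B_0}<z<\exp(\sqrt{\log x})$,*
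$$\sum_{p\le x}f(p+h)\log p=\sum_{n\le x}\nu_z(n)f(n+h)+O\big(x(\log x)^{-1/2+\varepsilon}\big).$$

These results do not allow a factor $e(\theta p)$. That factor is not multiplicative in $p+h$, and it does not split when $p$ is replaced by a product $mn$. Our main theorem allows every nilsequence (see Subsection 2.1). Throughout, $W=\prod_{p\le w}p$.

**Theorem A.** *Fix $h\ne0$ and a filtered nilmanifold $G/\Gamma$. There is $c>0$ such that, for all large $w$,*
$$\limsup_{x\to\infty}\ \sup_{b,f,\psi}\ \Bigg|\frac{\varphi(W)}x\sum_{\substack{n\le x\\ n\equiv b\ (W)}}\Big(\Lambda(n)-\frac W{\varphi(W)}\Big)f(n+h)\psi(n)\Bigg|\ll w^{-c}.$$
*The supremum is over $b$ coprime to $W$, $f\in\mathcal M$, and nilsequences $\psi$ on $G/\Gamma$ of Lipschitz norm at most $1$.*

The first consequence is the Daboussi–Kátai theorem for shifted primes.

**Corollary B.** *Let $h\neq 0$, and let $g$ be a real polynomial with an irrational non-constant coefficient. Then*
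$$\sup_{f\in\mathcal M}\Big|\sum_{p\le x}f(p+h)e(g(p))\Big|=o(\pi(x)).$$
*In particular, $g(p)+a(p+h)$ is uniformly distributed mod $1$ for every real additive function $a$.*

As in [BKLR], let $\mathcal D^{(\infty)}$ be the class of sets $\{n:f_1(n)=z_1,\dots,f_r(n)=z_r\}$, where the $f_i$ are arbitrary multiplicative functions.

**Corollary C.** *Let $E\in\mathcal D^{(\infty)}$ and $h\ne0$. Suppose that the primes $p_1<p_2<\cdots$ with $p_j+h\in E$ have positive lower density among the primes. Then $(g(p_j))$ is uniformly distributed mod $1$ for every $g$ as in Corollary B. Moreover, in every totally ergodic system $(X,\mu,T)$,*
$$\frac1N\sum_{j\le N}F\circ T^{p_j}\to\int F\,d\mu\quad\text{in }L^2,\qquad F\in L^2(\mu).$$

The uniformity in $\psi$ gives control of Gowers norms. For $1\le b\le W$ coprime to $W$, put $\Lambda_{W,b}(n)=\frac{\varphi(W)}W\Lambda(Wn+b)$.

**Theorem D.** *For every $h\ne0$ and $s\ge2$,*
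$$\lim_{w\to\infty}\limsup_{N\to\infty}\ \sup_{b,\ f\in\mathcal M}\big\|(\Lambda_{W,b}(n)-1)f(Wn+b+h)\big\|_{U^s[N]}=0.$$

**Theorem E.** *Let $\ell_1,\dots,\ell_t:\mathbb Z^d\to\mathbb Z$ be affine forms with fixed, nonzero, pairwise non-proportional linear parts and constant terms $O(N)$. Let them be positive on a convex set $\mathcal C\subset[-N,N]^d$, and fix nonzero integers $h_i$. Let $f_i\in\mathcal M$, possibly depending on $N$, and let $c_i$ be constants with $\|f_i-c_i\|_{U^s[CN]}\to0$ for all fixed $s,C$. Then*
$$\sum_{n\in\mathcal C\cap\mathbb Z^d}\prod_{i=1}^t\Lambda(\ell_i(n))f_i(\ell_i(n)+h_i)=c_1\cdots c_t\operatorname{vol}(\mathcal C)\prod_p\beta_p+o(N^d),$$
*where $\beta_p=(1-1/p)^{-t}\,\mathbb P_{n\bmod p}\big(p\nmid\ell_1(n)\cdots\ell_t(n)\big)$.*

The system formed by the $\ell_i$ and the $\ell_i+h_i$ has infinite complexity, so the theorems of [GT1] and [FH] do not apply to it.

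**Corollary F.**

1. *Fix $u\ge1$. Among the representations of a large odd $N$ as $p_1+p_2+p_3$, a proportion $\rho(u)^3+o(1)$ have $P^+(p_i-1)\le N^{1/u}$ for all $i$. Here $\rho$ is Dickman's function.*
2. *Fix $k\geq2$ and $h\ne0$. Among the $k$-term arithmetic progressions of primes up to $N$, each sign pattern of the Liouville values $\lambda(p_1+h),\dots,\lambda(p_k+h)$ has frequency $2^{-k}+o(1)$.*

**Sources of the method.** The determinant equation, its enlargement by auxiliary primes, the associated lattice boxes and the division into major and minor arcs come from [OA]. Prime factors of polylogarithmic size with arbitrary coefficients are used in [Hu], which also shortens the moment argument of [OA]. The major arc argument follows Matomäki and Radziwiłł [MR]. No result of the 2026 preprints is assumed below.

The new ingredient is a treatment of the graph that tolerates oscillating edge weights. One comparatively large prime at each vertex supplies all the randomness, and the other primes only raise the degree. Along suitable progressions the weighted graph becomes a random submatrix of a fixed matrix. A matrix concentration inequality then reduces its norm to a sum over hexagons, in which the nilsequence cancels.

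**Structure of the paper.** Section 2 collects the tools. Section 3 proves Theorem A. Section 4 proves Corollaries B and C, and Section 5 proves Theorems D and E and Corollary F.

## 2. Preliminaries

Put $L=\log x$. The shift $h$, the modulus $W$, the nilmanifold $G/\Gamma$ and all exponents are fixed as $x\to\infty$. Other data may depend on $x$. Statements proved for all such data are therefore uniform, and we may pass to subsequences. The letters $c$ and $C$ denote small and large positive constants.

### 2.1. Nilsequences

We use the terminology of [GT2]. A *nilsequence* is $\psi(n)=F(g(n)\Gamma)$, with $g$ a polynomial sequence and $\|F\|_{\rm Lip}\le1$. This norm includes the supremum norm, and the metric on $G$ is right-invariant.

Mal'cev coordinates identify $G$ with $\mathbb R^m$ and $\Gamma$ with $\mathbb Z^m$. The $i$th coordinate of a product is the sum of the $i$th coordinates plus a rational polynomial in the earlier ones. The coordinates of $g$ are polynomials of bounded degree, so $g$ extends to $\mathbb R$.

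**Theorem 2.1** ([GT2, Theorem 2.9 and Lemma 4.5]). *Let $0<\delta<1/2$. The exponents below depend only on the dimension and degree.*

*(a) Suppose that $(g(n)\Gamma)_{n\le H}$ is not $\delta$-equidistributed on a nilmanifold with a $1/\delta$-rational basis. Then there is a nontrivial horizontal character $\eta$ of size $\ll\delta^{-O(1)}$ such that $\eta(g(n))=\sum_r\theta_rn^r$ satisfies $\|\theta_r\|\ll\delta^{-O(1)}H^{-r}$ for $r\ge1$.*

*(b) Suppose that a real polynomial $\theta n^r+\cdots$ lies within $\varepsilon\le\delta/4$ of an integer for $\delta H$ values of $n\le H$. Then $\|\ell\theta\|\ll\varepsilon\delta^{-O(1)}H^{-r}$ for some $1\le\ell\ll\delta^{-O(1)}$.*

**Definition 2.2.** A sequence is *minor* if it is a nilsequence on $G/\Gamma$ minus a constant of modulus at most $1$, and it also has a representation $F'(g'(n)\Gamma')$ with the following properties.

- The dimension and degree are bounded.
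- The rationality of the basis and $\|F'\|_{\rm Lip}$ are $L^{O(1)}$, and $\int F'=0$.
- For every fixed $B$ and all large $x$, the orbit $(g'(n)\Gamma')_{n\le x}$ is totally $L^{-B}$-equidistributed.

**Lemma 2.3.** *Let $\psi$ be a nilsequence. Along a subsequence, there are a modulus $\ell\le L^{O(1)}$ and a partition of $[1,x]$ into $L^{O(1)}$ intervals with the following property. On each residue class mod $\ell$ in each interval, $\psi$ is the sum of a constant, a minor sequence and $O(1/L)$.*

*Proof.* Consider subsequences and factorizations $g=\varepsilon g'\gamma$ in which $\varepsilon$ is $(L^{C},x)$-smooth, $\gamma$ is $L^C$-rational with period $\ell\le L^C$, and $g'$ lies in a connected $L^C$-rational subgroup $G'$, for some fixed $C$. Choose one with $\dim G'$ minimal.

Then $g'$ is totally $L^{-B}$-equidistributed in $G'/(G'\cap\Gamma)$ for every $B$. Otherwise [GT2, Proposition 9.2] factors it further along a subsequence, and the factors combine as in [GT2, §10] to lower the dimension.

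On a residue class mod $\ell$ in an interval of length $xL^{-C-1}$ we have $\psi(n)=F(\varepsilon_0g'(n)\gamma_0\Gamma)+O(1/L)$, with $\varepsilon_0,\gamma_0$ constant. The main term is a nilsequence on $\gamma_0^{-1}G'\gamma_0$. Complexity and total equidistribution pass to this group with polynomial losses [GT3, §2 and Appendix B]. Subtract the mean. ∎

The next lemma refines the familiar fact that polynomial phases [Go] and nilsequences [LSS] are almost constant on long progressions.

**Lemma 2.4.** *Let $g:\mathbb R^r\times\mathbb R\to G$ have polynomial coordinates, with $r$ and the degrees bounded. Any interval of $H$ integers can be partitioned into progressions $\{k_0+tj:0\le j<H'\}$, with $t\le H$ and $H'\gg H^c$, on each of which*
$$g(y,k_0+tj)=\varepsilon(y,j)\lambda(y,j).$$
*The coordinates of both factors are polynomials of bounded degree. Those of $\lambda$ have integer coefficients. Those of $\varepsilon$, as polynomials in $y$, have coefficients that are $O(1)$ and vary by $O(H^{-c})$ along the progression.*

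*Proof.* First take one real polynomial with leading term $\theta k^s$. Weyl's inequality gives $t\le H^{1/2}$ with $\|\theta t^s\|\ll H^{-c}$. On progressions of difference $t$ and length $\asymp H^{c/2s}$, the new leading term is an integer multiple of $j^s$ up to $O(H^{-c/2})$. Repeat with the lower terms. In this way, and with a smaller $c$, boundedly many polynomials can each be written as an integer polynomial plus a constant in $[0,1)$ plus $O(H^{-c})$.

Now choose the coordinates of $\varepsilon$ and $\lambda$ in order. Once the first $i-1$ are chosen, the equation $g=\varepsilon\lambda$ prescribes $\varepsilon_i+\lambda_i$ as a real polynomial in $(y,j)$ of bounded degree. Apply the first paragraph to the coefficient of each monomial in $y$. Later subdivisions preserve the properties already obtained. ∎

For $y\in d^{-1}\mathbb Z^r$, the lemma gives
$$F(g(y,k_0+tj)\Gamma)=F(\varepsilon(y,0)\lambda(y,j)\Gamma)+O\big((1+|y|)^CH^{-c}\big).\tag{2.1}$$
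The main term has period $Cd^C$ in $j$, for a fixed integer $C$. Indeed, the coordinates of $\lambda(y,j)^{-1}\lambda(y,j')$ are polynomials with bounded denominators that vanish when $j=j'$.

Suppose that an interval is partitioned into progressions of length at least $H'$. Let $k$ be uniform in the interval, and let $t(k)$ be the difference of its progression. For every class $a$ mod $d$,
$$\mathbb P\big(k\equiv a\ (d),\ (t(k),d)>1\big)=d^{-1}\,\mathbb P\big((t(k),d)>1\big)+O(1/H').\tag{2.2}$$
To see this, subtract from the whole interval the progressions with $(t,d)=1$, on which the class has density $1/d+O(1/H')$.

### 2.2. Sifted sequences

We use the fundamental lemma [IK, Lemma 6.3] in the following form. Sifting $H\ge z^C$ consecutive integers by at most two classes modulo each prime $p\le z$ leaves the expected number, up to a factor $1+O(e^{-c\log H/\log z})$. We also use van der Corput's bound
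$$\sum_{U<n\le U'}(n+\beta)^{i\tau}\ll \frac U{1+|\tau|}+Ux^{-c(\delta)}\tag{2.3}$$
for $x^\delta\le U<U'\le2U\le 2x$, $0\le\beta\le1$ and $|\tau|\le x^4$.

Call $n$ *rough* if $P^-(n)>z_0:=\exp(L^{1/4})$. Put $\nu=\nu_{z_0}$, and let $\Lambda'$ be the restriction of $\Lambda$ to rough primes.

**Definition 2.5.** Let $0\le\rho\le L^{O(1)}$ be supported on rough integers. It is *regular up to $y_0$* if, for every fixed $B$,
$$\sum_{n\le y,\ n\equiv r\ (\ell)}\rho(n)n^{i\tau}=\frac{y^{1+i\tau}}{(1+i\tau)\varphi(\ell)}+O(y_0L^{-B})$$
whenever $y\le y_0$, $\ell\le L^B$, $(r,\ell)=1$ and $|\tau|\le x^3$.

A *weight of scale $U$* is a sequence $0\le\gamma\le L^{O(1)}$, supported on integers $m\in(U,2U]$ with $P^-(m)>x^c$, such that $\sum\gamma(m)/m=1$.

**Lemma 2.6.** *Both $\Lambda'$ and $\nu$ are regular up to any $y_0\in[x^\delta,x]$. If $y_0\le x$, $\gamma$ is a weight of scale $U$ and $\rho$ is regular up to $y_0/U$, then $\gamma*\rho$ is regular up to $y_0$.*

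*Proof.* For $\Lambda'$ this is the standard consequence of the Siegel–Walfisz theorem and the Vinogradov–Korobov region. For $\nu$, use the fundamental lemma and partial summation when $|\tau|\le L^{B'}$, with $B'$ large. For larger $\tau$, replace the rough indicator by sieve weights of level $x^{\delta/4}$, with $\ell^1$ error $O(y_0e^{-cL^{3/4}})$, and apply (2.3).

For the convolution, apply regularity at $y/m$ and sum against $\gamma(m)m^{i\tau}$. The size condition holds because an integer up to $x$ has $O(1)$ divisors in the support of $\gamma$. ∎

### 2.3. Random submatrices

The following lemma is in the style of [RV, Tr].

**Lemma 2.7.** *Let $\xi_q$ be finitely many independent random variables with finite ranges. Let a finite set $\mathcal V$ be partitioned into parts indexed by the pairs $(q,\xi)$, with coordinate projections $\Pi_{q,\xi}$. Put*
$$\Pi=\sum_q\Pi_{q,\xi_q},\qquad \varpi=\mathbb E\Pi.$$
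*Let $T$ be a Hermitian matrix on $\mathcal V$ that vanishes between parts with the same $q$. For $R\ge2+2\log|\mathcal V|$,*
$$\big(\mathbb E\|\Pi T\Pi\|^R\big)^{1/R}\ll\|\varpi^{1/2}T\varpi^{1/2}\|+\sqrt R\max\|\Pi_{q,\xi}T\varpi^{1/2}\|+R\max\|\Pi_{q,\xi}T\Pi_{p,\xi'}\|.$$

*Proof.* For independent positive semidefinite matrices $Z_i$ of dimension $|\mathcal V|$, [CGT, Theorem A.1] gives
$$\Big(\mathbb E\Big\|\sum Z_i\Big\|^{R/2}\Big)^{1/R}\ll\Big\|\sum\mathbb EZ_i\Big\|^{1/2}+\sqrt R\,\big(\mathbb E\max\|Z_i\|^{R/2}\big)^{1/R}.$$
Taking $Z_q=S\Pi_{q,\xi_q}S^*$ for a fixed matrix $S$ yields
$$(\mathbb E\|S\Pi\|^R)^{1/R}\ll\|S\varpi^{1/2}\|+\sqrt R\max\|S\Pi_{q,\xi}\|.\tag{2.4}$$
Splitting the indices $q$ at random into two sets shows that the moment in the lemma is at most four times that of $\|\Pi T\Pi'\|$, where $\Pi'$ is an independent copy of $\Pi$. Apply (2.4) to $\Pi'$ with $S=\Pi T$. Then apply it to $\Pi$ in each resulting term, after taking adjoints. The maximum over parts costs only $|\mathcal V|^{1/R}\ll1$. ∎

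## 3. Orthogonality along shifted primes

### 3.1. Three propositions and the proof of Theorem A

The main work is a bilinear estimate.

**Proposition 3.1.** *Fix $\delta>0$, $B\ge1$ and $C_1$, and put $Y=L^{2B+3}$ and $K=\lceil100B\rceil$. Let*
$$x/L^2\le X=MN\le x,\qquad x^\delta\le N\le x^{1/2-\delta}.$$
*Let $\alpha,\beta$ be bounded by $1$ and supported on the rough integers in $(M,2M]$ and $(N,2N]$ respectively. Assume one of the following.*

*(i) $\psi$ is minor.*

*(ii) $\psi=1$, and for every fixed $B'$,*
$$\sum_{m\equiv r\ (\ell)}\alpha_mm^{i\tau}\ll ML^{-B'}\qquad(\ell\le L^{B'},\ |\tau|\le x^3),\tag{3.1}$$
*or the same holds with $\beta,N$ in place of $\alpha,M$.*

*Then there is $C_2$, depending only on the fixed data, with the following property. Let $\mathcal S_1,\dots,\mathcal S_K,\mathcal P$ be the sets of primes in disjoint intervals $(S_i,2S_i]$ and $(P,2P]$, where $Y\le S_i\le L^{C_1}$ and $L^{C_2}\le P\le L^{O(1)}$. Let $\mathcal A$ consist of the products of one prime from each of these $K+1$ sets. Then, for $f\in\mathcal M$,*
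$$\sum_y\Big|\sum_{a\in\mathcal A}f(a)\sum_{mn+h=ay}\alpha_m\beta_n\psi(mn)\Big|\ll XL^{-B}.$$

With $w,b,f,\psi$ as in Theorem A, write
$$\langle\rho\rangle=\frac{\varphi(W)}x\sum_{n\le x,\ n\equiv b\ (W)}\rho(n)f(n+h)\psi(n).$$

**Proposition 3.2.** *Let $\gamma$ be a weight of scale $U$, where $x^\delta\le\min(U,x/U)\le x^{1/2-\delta}$. If $\rho_1,\rho_2$ are regular up to $x/U$, then $\langle\gamma*\rho_1\rangle=\langle\gamma*\rho_2\rangle+o(1)$.*

**Proposition 3.3.** *Let $w$ be large and $\varepsilon>0$ small. For $w\le z\le x^\varepsilon$,*
$$\langle\nu_z\rangle=\langle\nu_w\rangle+O(w^{-c}+e^{-c/\varepsilon})+o(1).$$

*Proof of Theorem A.* Put $\varepsilon=1/\log w$ and $z=x^\varepsilon$, and let $\delta>0$ be small. Define
$$\gamma_0(m)=\frac L{\log(x/m)}\,\mathbf 1_{z<x/m\le x^{1/2-\delta}}\,\mathbf 1_{P^-(m)>x/m}.$$
Then $\sum\gamma_0(m)/m\ll_\varepsilon1$. We claim that
$$\sum_{n\le x}\big|LV(z)\nu_z(n)-\Lambda(n)-\gamma_0*\Lambda'(n)\big|\ll\delta x+o(x).\tag{3.2}$$

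The integers $n\le x/L$ contribute $o(x)$. For larger composite $n$, write $n=pm$ with $p=P^-(n)$, so that $p\le x/m<pL$. A term of $\gamma_0*\Lambda'(n)$ can only arise in this way, and it equals $(1+o(1))L$. A mismatch therefore requires one of the following:

- $p>x^{1/2-\delta}/L$;
- $z/L<p\le z$;
- $m$ has a prime factor in $[p,pL]$, where $z<p\le x^{1/2-\delta}$.

By the upper bound sieve, the first case accounts for $O(\delta x/L)+o(x/L)$ integers and the other two for $O_{\varepsilon,\delta}(x\log L/L^2)$. This proves (3.2).

Split $\gamma_0=\sum_Uc_U\gamma_U$ dyadically, with $\sum\gamma_U(m)/m=1$. Terms with $c_U<L^{-2}$ are negligible, and the other $\gamma_U$ are weights. Comparing total masses in (3.2) gives
$$\sum_Uc_U=LV(z)\big(1+O(e^{-c/\varepsilon})\big)-1+O(\delta)+o(1).\tag{3.3}$$
Proposition 3.2 gives $\langle\gamma_U*\Lambda'\rangle=\langle\gamma_U*\nu\rangle+o(1)$.

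Next we show that $\langle\gamma_U*\nu\rangle=\langle\nu\rangle+o(1)$. Take a union of dyadic intervals in $(x^{\delta_1},x^{\varepsilon/10}]$ whose primes have a large reciprocal sum $\mathcal E$. Let $\pi_0$ be $1/\mathcal E$ times the indicator of these primes. Expanding the square and using the fundamental lemma gives
$$\sum_{n\le y}\nu(n)\big(\pi_0*1(n)-1\big)^2\ll y/\mathcal E\qquad(x^\varepsilon/2\le y\le x).$$
Hence $\sum_{n\le y}|\nu-\pi_0*\nu|\ll y\mathcal E^{-1/2}$. Now $\pi_0$ is a convex combination of weights. Lemma 2.6 and Proposition 3.2, applied to each of them, give
$$\langle\pi_0*(\gamma_U*\nu)\rangle=\langle\pi_0*\nu\rangle+o(1).$$
Letting $\delta_1\to0$, so that $\mathcal E\to\infty$, proves the assertion.

We conclude from (3.2) that
$$\langle\Lambda\rangle=LV(z)\langle\nu_z\rangle-\Big(\sum_Uc_U\Big)\langle\nu\rangle+O_w(\delta)+o(1).$$
By Proposition 3.3, both averages on the right equal $\langle\nu_w\rangle+O(w^{-c})+o(1)$. Use (3.3) and $LV(z)\ll\log w$, and let $\delta\to0$. ∎

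**Question 3.4.** Does Corollary B hold for the Hardy field functions of [BKLR]? Does Theorem A hold with $f_1(n+h_1)f_2(n+h_2)$ in place of $f(n+h)$? The present argument settles neither.

### 3.2. Proof of Proposition 3.2

Pass to a subsequence and apply Lemma 2.3. Its error is harmless, because $\gamma*\rho_i$ is regular up to $x$ and so has mass $O(x)$.

Split both variables of the convolution into classes mod $W\ell$ and into intervals of ratio $1+L^{-C}$. Discard the boxes that contain a product below $x/L$, and those whose products straddle an endpoint of an interval from Lemma 2.3. By regularity, their total mass is $o(x)$ when $C$ is large.

There remain $L^{O(1)}$ boxes. On each, the class of $mn$ mod $W$ is fixed, and $\psi(mn)$ is a constant plus a minor sequence. After normalization, the restriction of $\rho_1-\rho_2$ satisfies (3.1). Fix $B$ so that $L^{B-2}$ exceeds the number of boxes times the size of the coefficients.

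Let $\mathcal E$ be large. Choose $K$ disjoint ranges of primes in $(Y,L^{C_1}]$, with $C_1$ large, and then one range in $(L^{C_2},L^{O(1)}]$. Each range is to be a union of dyadic intervals, with reciprocal sum $\mathcal E_i\ge\mathcal E$. Let $\omega_i(n)$ count the prime divisors of $n$ in the $i$th range, and put $\mathcal W=\prod_i\omega_i/\mathcal E_i$.

For $d\le L^{O(1)}$ coprime to $h$, regularity shows that $\gamma*\rho_i$ has mass $x/\varphi(d)+O(xL^{-B'})$ on the $n\le x$ with $d\mid n+h$, for every $B'$. Expanding the square gives
$$\sum_{n\le x}\gamma*\rho_i(n)\,(\mathcal W(n+h)-1)^2\ll_Kx/\mathcal E.$$
We may therefore insert $\mathcal W(n+h)$ at a total cost $O_K(x\mathcal E^{-1/2})$.

By the same mass estimate, squares of the chosen primes contribute $o(x)$. So we may replace $f(n+h)\mathcal W(n+h)$ by
$$\prod_i\mathcal E_i^{-1}\sum_{n+h=ay}f(a)f(y),$$
where $a$ has one prime from each range. There are at most $L$ choices of dyadic intervals. Proposition 3.1, with $M$ the size of the longer variable, bounds the total by $o(x)$. Let $\mathcal E\to\infty$. ∎

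### 3.3. Proof of Proposition 3.3

On the class $b$ mod $W$, write $\nu_u=(W/\varphi(W))\vartheta_u$. Thus $\vartheta_u$ is the normalized indicator of having no prime factor in $(w,u]$. Put
$$u_0=z,\qquad u_{i+1}=\max(w,(\log u_i)^{10}),$$
stopping at $w$, and put $\Delta_i=\vartheta_{u_i}-\vartheta_{u_{i+1}}$.

We follow Kátai's argument, using the primes $a\equiv1\pmod W$ in a union of dyadic intervals filling $(L^{40},\exp(L^{1/5})]$. Their reciprocal sum tends to infinity. By the fundamental lemma, the normalized number of these primes dividing $n+h$ has mean square distance $O(e^{-c/\varepsilon})+o(1)$ from $1$, with either weight $\vartheta_z$ or $1$. Insert this count, discard the terms with $a^2\mid n+h$, and write $n+h=ay$. Then $y\equiv b+h\pmod W$.

Restrict $a$ to a dyadic interval $(P,2P]$, write $\vartheta_z-1=\sum_i\Delta_i$, and apply Cauchy–Schwarz in $y$. Fix $i$, and put $u=u_i$, $u'=u_{i+1}$ and $H=\min(e^{(\log u)^2},x^{1/2})$. It suffices to prove
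$$\mathbb E_{a,a'}\Big|\sum_y\Delta_i(ay-h)\Delta_i(a'y-h)\psi(ay-h)\overline{\psi(a'y-h)}\Big|\ll\frac x{PW}\Big(u'^{-1/2}+e^{-c\log H/\log u}\Big),\tag{3.4}$$
because the square roots of the brackets sum to $O(w^{-c}+e^{-c/\varepsilon})$. The terms $a=a'$ are acceptable, since $|\Delta_i|\ll\log u$ and $P\ge L^{40}$.

For $a\ne a'$, cut the range of $y$ into segments of $\asymp H$ terms and apply Lemma 2.4 on $G\times G$, with $r=0$. We get progressions of difference $Wt$ on which the product of nilsequences is constant up to $O(H^{-c})$.

Discard a progression if some prime $p\in(u',u]$ divides both $t$ and $(ay-h)(a'y-h)$. By (2.2), the discarded progressions cover a proportion $O(\log H/u'+uH^{-c})$. Since $u'\ge(\log u)^{10}$, their contribution is acceptable.

On any other progression, expand $\Delta_i\Delta_i$ into four terms and apply the fundamental lemma. The local factors at primes $p\le u'$ are the same in all four; call their product $\mathfrak S$. For $u'<p\le u$ the local factor is $1+O(p^{-2})$, or $1+O(1/p)$ when $p\mid taa'(a-a')$. The main terms thus cancel, leaving a mean value
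$$\ll\mathfrak S\,e^{-c\log H/\log u}+(\log u)^2\Big(\frac{\log H}{u'}+\sum_{p\mid aa'(a-a'),\ p>u'}\frac1p\Big).$$
If the last bracket exceeds $1$, this bound is trivial.

By the Brun–Titchmarsh inequality, the sum over $p$ has mean $O(1/u')$ over $a,a'$. The mean of $\mathfrak S$ over the progressions, weighted by length, is at most a constant times the mean of $\vartheta_{u'}(ay-h)\vartheta_{u'}(a'y-h)$. By the sieve this is $O(\prod_{p\mid a-a',\,p>w}(1+1/p))$, which has bounded mean over $a,a'$. This proves (3.4). ∎

### 3.4. Proof of Proposition 3.1

Put $A_0=\prod S_i$, $A=PA_0$ and $Q=P^{c_0}$, where $c_0>0$ is small in terms of $\delta$ and $G/\Gamma$. We write $\lesssim$ for an inequality up to a power of $L$ whose exponent does not depend on $P$. Take $C_2$ so large that all such powers are below $Q^{1/10}$. Elements of $\mathcal A$ are written $a=p\mathfrak a$ and $b=q\mathfrak b$, with $p,q\in\mathcal P$.

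**Step 1: the determinant equation.** Apply Cauchy–Schwarz in $y$. For each pair $a,b$, Shiu's bound [Sh] shows that the system $mn+h=ay$, $rs+h=by$ has $O(XL^3/A)$ solutions. There are $O(A^2/Y)$ pairs with $(a,b)>1$. For coprime pairs the system is equivalent to
$$bmn-ars=h(a-b).$$

Let $\Theta(\varrho)=\max(0,1-(X/Y)|\log\varrho|)$. On solutions, $\Theta(bmn/ars)=1-O(1/Y)$. For $\kappa:\mathbb Z\to\mathbb C$ define
$$\mathcal Q(\kappa)=\sum_{(a,b)=1}f(a)\overline{f(b)}\sum_{m,n,r,s}\alpha_m\beta_n\overline{\alpha_r\beta_s}\,\psi(mn)\overline{\psi(rs)}\,\Theta\Big(\frac{bmn}{ars}\Big)\kappa\big(bmn-ars+h(b-a)\big).$$
It suffices to show that
$$\mathcal Q(\mathbf 1_{\{0\}})\ll AXL^3/Y.\tag{3.5}$$
In each nonzero term, $bmn-ars$ is $O(AY)$, and it is nonzero because $a\neq b$ and $m,n,r,s$ are rough. Hence $(m,s)=(r,n)=1$.

In case (i), put $\kappa=\mathbf 1_{\{0\}}$. In case (ii), let $\mathfrak M\subset\mathbb R/\mathbb Z$ consist of the points within $Q/A$ of a rational with denominator at most $Q$, and put
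$$\kappa_{\mathfrak M}(n)=\int_{\mathfrak M}e(\theta n)\,d\theta,\qquad\kappa=\mathbf 1_{\{0\}}-\kappa_{\mathfrak M}.$$
Note that $|\kappa_{\mathfrak M}|\ll Q^3/A$. The following lemma is proved in Subsection 3.6.

**Lemma 3.5.** *In case (ii), $\mathcal Q(\kappa_{\mathfrak M})\lesssim PX/Q$.*

It remains to bound $\mathcal Q(\kappa)$ in both cases.

**Step 2: the matrix.** Put $J=\lfloor L^{1/10}\rfloor$. Let $\mathcal D$ consist of the products of $J$ distinct primes from each $\mathcal S_i$, and define $\mathcal D^+$ likewise with $J+1$ primes. A *block* is a pairwise coprime triple $(D,\mathfrak a,\mathfrak b)$ with $D\in\mathcal D$. Each coprime pair $\mathfrak a,\mathfrak b$ lies in
$$\mathfrak n=\prod_i\binom{|\mathcal S_i|-2}J$$
blocks, and $|\mathcal D^+|\ll\mathfrak nA_0J^{-K}$.

Let $Z$ be a power of $2$ and let $\sigma\in(Z,2Z]$. A *vertex* is a pair $(d,\mathbf z)$ such that:

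- $d=q\mathfrak d$, with $q\in\mathcal P$, $\mathfrak d\in\mathcal D^+$ and $\mathfrak d\asymp ZN/(PM)$;
- $\mathbf z=(u,v)\in\mathbb Z^2$ is primitive, $v\in(N,2N]$ is rough, and $|u-\sigma v|\le2dY/N$;
- $d\mid u$.

Distinct reduced fractions with denominators at most $2N$ are at least $1/4N^2$ apart. So each $d$ carries $O(Y)$ vertices.

For a block and primes $p\ne q$, define the entry of $T_\sigma$ from $(Db,(Dbm,s))$ to $(Da,(Dar,n))$ to be
$$f(\mathfrak a)\overline{f(\mathfrak b)}\,\kappa\big(bmn-ars+h(b-a)\big)\,\psi(mn)\overline{\psi(rs)}.$$
All other entries are zero. The matrix is Hermitian. We call the part coming from $\mathbf 1_{\{0\}}$ *exact*, and the part coming from $\kappa_{\mathfrak M}$ *dense*. Put
$$\Phi_\sigma(d,(dm,s))=\overline{f(q)}\,\alpha_m\overline{\beta_s}\,\mathbf 1_{\sigma\le dm/s<\sigma e^{Y/X}}.$$
Then $|\Phi_\sigma|\le1$ and $\|\Phi_\sigma\|_2^2\ll\mathfrak nAYJ^{-K}$. Integrating the product of the two indicators gives $(Y/X)\Theta$. Therefore
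$$\mathfrak n\frac YX\,\mathcal Q(\kappa)=\int_0^\infty\sum_{\mathsf v,\mathsf v'}T_\sigma(\mathsf v,\mathsf v')\Phi_\sigma(\mathsf v)\overline{\Phi_\sigma(\mathsf v')}\,\frac{d\sigma}\sigma .$$
Only $O(J)$ values of $Z$ contribute, and they satisfy $x^\delta\le Z\le x^2$.

Fix $Z$, and take $\sigma$ uniformly at random in $(Z,2Z]$. We shall alter the entries by $O(x^{-c})$ and delete some of them, obtaining a matrix $T^\flat_\sigma$ with
$$\mathbb E\|T_\sigma^\flat\|\ll L^{1/5}J^{K/2}Y^{1/2},\tag{3.6}$$
$$\mathbb E\sum_{\text{deleted in a given block}}|T_\sigma(\mathsf v,\mathsf v')|\lesssim P/Q.\tag{3.7}$$
There are $x^{o(1)}$ entries, so the alterations are negligible. There are at most $\mathfrak nA_0^2$ blocks. Thus (3.6) and (3.7) give
$$\mathcal Q(\kappa)\ll AX\big(L^{1/5}J^{1-K/2}Y^{1/2}+Q^{-1/2}\big),$$
which proves (3.5) by the choice of $K$.

**Step 3: the geometry of a block.** Within a block, divide the first coordinates by $D$. The vertices become primitive points $\mathbf z=(bm,s)$ and $\mathbf z'=(ar,n)$ of
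$$\mathcal B=\{(u,v):|v|\le2N,\ |u-\sigma v/D|\le2^{K+2}AY/N\}.$$
This parallelogram contains $O(AY)$ primitive points with $v>N$. The exact edges are given by $\det(\mathbf z,\mathbf z')=h(a-b)$.

Call the block *degenerate* if $P^{-1/2}Q^{-2}\mathcal B$ contains a nonzero lattice point. This depends only on $\sigma$ mod $D$. A union bound over $v$ shows that it has probability $\lesssim Q^{-4}$.

In a nondegenerate block, Minkowski's second theorem gives a basis of $\mathbb Z^2$ lying in $\mathcal B$. In this basis the points of $\mathcal B$ have coordinates bounded by $H_1$ and $H_2$, where
$$H_1H_2\asymp AY,\qquad P^{1/2}Q^{-2}\ll H_i\ll P^{1/2}Q^2.\tag{3.8}$$

**Lemma 3.6.** *Consider only nondegenerate blocks.*

*(a) A vertex has at most one exact edge to the vertices with a given prime $p$.*

*(b) Given a vertex $\mathbf z=(bm,s)$ and a block, there are $O(AY/A_0^2)$ pairs $(\mathbf z',p)$ with $\mathbf z'=(u',n)\in\mathcal B$, $\mathfrak a\mid u'$ and $\det(\mathbf z,\mathbf z')=h(p\mathfrak a-b)$.*

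*Proof.* (a) Two such edges give
$$q\mathfrak b(mn+h)=p\mathfrak a(rs+h),\qquad q\mathfrak b'(mn'+h)=p\mathfrak a'(r's+h).$$
Thus $p\nmid m$ and $p\mid n-n'$. Put $v=\mathfrak b'(n-n')/p$ and $u=\mathfrak a\mathfrak b'r-\mathfrak a'\mathfrak br'$. Subtracting suitable multiples of the two equations gives
$$q\mathfrak bmv-su=h(\mathfrak a\mathfrak b'-\mathfrak a'\mathfrak b).$$
Hence $|v|\ll A_0N/P$ and $|u-\sigma v/D|\ll A_0^2Y/N$, where $D$ belongs to the first edge. So $(u,v)\in O(A_0/P)\mathcal B$, which forces $u=v=0$. Then $n=n'$ and $\mathfrak a/\mathfrak b=\mathfrak a'/\mathfrak b'$, and the edges coincide.

(b) The conditions imply $\mathfrak a\mid mn+h$. So $\mathbf z'$ lies in one class mod $\mathfrak a\mathbb Z^2$. By (3.8) there are $O(H_1H_2/A_0^2)$ such points, and each determines $p$. ∎

**Step 4: independence.** Write $\sigma=\sigma_0+k$ with $\sigma_0\in(0,1]$ and $Z\le k<2Z$, and fix $\sigma_0$. A *site* is a pair $(d,(u,v))$ that satisfies the vertex conditions at $\sigma_0$, except possibly $d\mid u$. There are $\exp(O(J\log L))$ sites.

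The shear $(u,v)\mapsto(u+kv,v)$ identifies the vertices at $\sigma$ with the sites for which $d\mid u+kv$. We call these sites *present*. Since $v$ is rough, presence is a single congruence on $k$ mod $d$. The shear preserves determinants, and hence the argument of $\kappa$.

Take the vector of one site, and complete it to a basis $(U_1,V_1),(U_2,V_2)$ of $\mathbb Z^2$ with $0\le V_2<V_1$. Any two sites have determinant $\exp(O(J\log L))$, so their coordinates in this basis obey the same bound. For sites with coordinates $(\zeta_1,\zeta_2)$ and $(\zeta_1',\zeta_2')$, the argument of the first factor $\psi$ is
$$mn=\sum_{i,i'}\frac{\zeta_i\zeta'_{i'}}d\,(U_i+kV_i)V_{i'}.$$

In case (i), apply Lemma 2.4 to
$$(y,k)\mapsto g\Big(\sum_{i,i'}y_{ii'}(U_i+kV_i)V_{i'}\Big),\qquad y\in\mathbb R^4,$$
where $g$ is the polynomial sequence in $G$ defining $\psi$. This partitions the range of $k$ into progressions $k_0+tj$ of length at least $x^c$. On each, replace the values of $\psi$ using (2.1). This changes the entries by $O(x^{-c})$. The factor $\psi(mn)$ now depends only on $j$ mod $Cd^C$, where $d$ is the label of the first vertex. The other factor depends in the same way on the label of the second vertex. In case (ii), use one progression, with $t=1$.

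Fix a progression. The modified matrix is defined and periodic for all $j\in\mathbb Z$. In the *periodic model*, $j$ is uniform over a full period. Let $\xi_q$ be the class of $j$ mod $q^C$, for $q\in\mathcal P$. Let $\xi_0$ be its class modulo $C$ times the $C$th power of the product of all primes in $\bigcup\mathcal S_i$. These variables are independent.

Given $\xi_0$, the presence of a site depends only on its $\xi_q$, and an entry depends only on $\xi_q$ and $\xi_p$. We are therefore in the setting of Lemma 2.7. Its index set consists of the triples $(q,\xi,\text{site})$ for which the site has prime $q$ and is present when $\xi_q=\xi$.

Call $q\in\mathcal P$ *special* if $q\mid t$. There are $O(L)$ special primes. A site that passes the divisibility test by $\mathfrak d$ and has a non-special prime $q$ is present with probability $1/q$.

For each block, let $\mathcal K$ be its part of the matrix $\varpi^{1/2}T\varpi^{1/2}$, with the special primes omitted. On the progression, $\mathcal K$ depends only on $j$ mod $C(D\mathfrak a\mathfrak b)^C$. Call the block *bad* if it is degenerate or $\|\mathcal K\|>Q^{-1/2}$. The following lemma is proved in Subsection 3.5.

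**Lemma 3.7.** *For $\sigma$ uniform in $(Z,2Z]$, each block is bad with probability $\lesssim Q^{-4}$.*

Define $T^\flat_\sigma$ by deleting the bad blocks and all entries that involve a special prime. It remains Hermitian, because exchanging $\mathfrak a$ and $\mathfrak b$ takes a block to its adjoint.

**Step 5: proof of (3.6).** Put $R=2\lceil L^{1/5}\rceil$. Apply Lemma 2.7 in the periodic model, conditionally on $\xi_0$. Each $\mathfrak d$ belongs to $O(J^KA_0)$ blocks. By Schur's test, the first norm in that lemma is $O(J^KA_0Q^{-1/2})=O(1)$.

For the other two norms, consider first the exact part. Lemma 3.6 applies at every real $\sigma$, and hence to every outcome of the model. By part (a), each $\Pi_{q,\xi}T^\flat\Pi_{p,\xi'}$ has at most one nonzero entry in each row and column. Its norm is $O(1)$. Also, the rows of $\Pi_{q,\xi}T^\flat\varpi^{1/2}$ have disjoint supports. By part (b), each row has squared norm
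$$\ll J^KA_0\cdot\frac1P\cdot\frac{AY}{A_0^2}=J^KY.$$

The dense part has entries $O(Q^3/A)$, with $\lesssim1$ nonzero entries per row or column between two given parts. It contributes $\lesssim Q^3/P$ and $\lesssim Q^3/\sqrt P$ to the respective norms. Thus, in the periodic model,
$$\big(\mathbb E\operatorname{Tr}(T^\flat)^R\big)^{1/R}\ll RJ^{K/2}Y^{1/2}.$$

The trace is a sum over at most $\exp(L^{1/3})$ closed walks of sites. The contribution of each walk, including the tests for bad blocks, has period at most $\exp(L^{1/3})$ in $j$. The actual progression has length at least $x^c$. So the mean trace on it differs from that in the model by $o(1)$. Since $\|T^\flat\|^R\le\operatorname{Tr}(T^\flat)^R$, we obtain (3.6).

**Step 6: proof of (3.7).** Fix a block and condition on $\sigma$ mod $D\mathfrak a\mathfrak b$. Write
$$\sigma/D=\sigma_1+\mathfrak a\mathfrak bk',\qquad0\le\sigma_1<\mathfrak a\mathfrak b.\tag{3.9}$$
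Our partition induces a partition of the range of $k'$ into progressions of length at least $x^c$, with the same special primes. The relevant sites are now pairs $(\mathbf z,q)$, with $\mathbf z$ in the parallelogram at $\sigma_1$. Presence is one congruence on $k'$ mod $q$.

There are $\lesssim P^3$ possible exact edges, since $\mathbf z,\mathbf z',q$ determine $p$. In the periodic model, an edge with non-special primes is present with probability $1/pq$, independently of whether the block is bad. These events have period $x^{o(1)}$, so the same holds on the progression up to $O(x^{-c})$. By Lemma 3.7, such edges contribute $\lesssim PQ^{-4}$ to (3.7).

For each $\sigma$, only $\lesssim P^2$ possible edges involve a special prime. By (2.2), their expected contribution is $\lesssim1$. Finally, the deleted dense entries contribute
$$\lesssim(Q^3/P)(P^2Q^{-4}+P)\lesssim P/Q.$$
This proves (3.7), and with it the proposition. ∎

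### 3.5. Proof of Lemma 3.7

By Step 3, we may restrict to nondegenerate blocks. We use the coordinates (3.8) and (3.9).

**Case (ii).** The entries do not depend on the values $\xi_q$. So $\|\mathcal K\|$ is at most twice the norm of the matrix
$$(pq)^{-1/2}\int_{\theta\notin\mathfrak M}e\big(\theta\det(\mathbf z,\mathbf z')+\theta h(q\mathfrak b-p\mathfrak a)\big)\,d\theta,$$
indexed by $(\mathbf z,q)$ and $(\mathbf z',p)$. The factor two accounts for removing the entries with $p=q$. Parseval's identity in $q$ and $p$ gives
$$\|\mathcal K\|\ll P^{-1}\sup_{\theta\notin\mathfrak M}\big\|\big(e(\theta\det(\mathbf z,\mathbf z'))\big)\big\|.$$
On the coordinate box, the last matrix is a tensor product of two matrices of the form $(e(\pm\theta mn))_{|m|\le H_1,|n|\le H_2}$ or their transposes.

Dirichlet's theorem gives a reduced fraction within $\ell^{-2}$ of $\theta$ whose denominator satisfies $Q<\ell\le A/Q$. By Vinogradov's bilinear estimate, each factor has squared norm
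$$\ll(H_1H_2/\ell+H_1+H_2+\ell)L\lesssim P/Q.$$
Hence $\|\mathcal K\|\lesssim1/Q$, and no nondegenerate block is bad.

**Case (i).** By Markov's inequality, it suffices to prove
$$\mathbb E\,\mathbf 1_{\rm nondegenerate}\operatorname{Tr}(\mathcal K\mathcal K^*)^3\lesssim Q^{-7}.\tag{3.10}$$
The trace is a sum over *hexagons*. These are sequences of sites $(\mathbf z_i,q_i)$, $i\in\mathbb Z/6\mathbb Z$, with $q_i\neq q_{i+1}$ and
$$\det(\mathbf z_i,\mathbf z_{i+1})=h(a_{i+1}-a_i),\qquad a_i=\begin{cases}q_i\mathfrak b,&i\text{ odd},\\ q_i\mathfrak a,&i\text{ even}.\end{cases}$$
Each hexagon contributes $O(P^{-6})$. It is determined by its six points and any one of its primes.

*Counting hexagons.* The points satisfy $\sum_i\det(\mathbf z_i,\mathbf z_{i+1})=0$. Given three consecutive points, there are $\lesssim P^2Q^4$ choices for the other three.

Indeed, fix $\mathbf z_6,\mathbf z_1,\mathbf z_2$ and choose $\mathbf z_3$. For each $\mathbf z_5$, the relation prescribes $\det(\mathbf z_4,\mathbf z_5-\mathbf z_3)$. The number of pairs $(\mathbf z_4,\mathbf z_5)$ is therefore at most the number of pairs with determinant zero in the doubled coordinate box. By the divisor bound in mean square, this is
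$$\ll H_1H_2L^3+(H_1+H_2)^2\lesssim PQ^4.$$

Together with (3.8), this gives three bounds.

- **(H1)** There are $\lesssim P^6Q^4$ hexagons.
- **(H2)** A given nonzero polynomial of bounded degree in the coordinates of three consecutive points vanishes on $\lesssim P^{11/2}Q^6$ of them.
- **(H3)** If, once the points are given, some $q_i$ must take one of $\lesssim1$ values, then there are $\lesssim P^5Q^4$ hexagons.

*Reduction to actual averages.* Hexagons with $q_i=q_{i+2}$ satisfy $\det(\mathbf z_{i+1},\mathbf z_{i+2}-\mathbf z_i)=0$ and fall under (H2). Those with $q_i=q_{i+3}$ fall under (H3), because $\mathfrak a\ne\mathfrak b$. Both kinds are negligible in (3.10). From now on the six primes are distinct.

By independence, the contribution of such a hexagon is a conditional expectation given $\xi_0$. The quantity averaged is the product of its six entries, times the indicator that all six sites are present. This quantity and its conditional expectation both have period $x^{o(1)}$. Their averages over a progression therefore agree up to $O(x^{-c})$.

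Undo the approximation (2.1), and restore the hexagons with special primes. By (2.2) with $d=q_1\cdots q_6$, and by (H3), restoring them costs $\lesssim Q^4/P$.

For each $\sigma_1$ and each hexagon, we are left with an average over the whole range of $k'$. The hexagon is present on one class mod $q_1\cdots q_6$. Let $v_i$ be the second entry of $\mathbf z_i$, and put $\ell=\mathfrak a\mathfrak b\,q_1\cdots q_6$. On that class, the product of the entries is a constant of modulus at most $1$ times
$$\prod_i\psi\Big(n_{i,+}+j\frac{\ell v_iv_{i+1}}{a_i}\Big)\overline{\psi\Big(n_{i,-}+j\frac{\ell v_iv_{i-1}}{a_i}\Big)},\qquad0\le j<H.\tag{3.11}$$
Here the $n_{i,\pm}$ are integers of size $O(x)$, and $H\asymp AM/(N\ell)$.

By (H1), the hexagons for which (3.11) has mean at most $Q^{-11}$ in modulus contribute $\lesssim Q^{-7}$. For any other hexagon, apply Theorem 2.1(a) on the twelfth power of the nilmanifold in Definition 2.2. We obtain horizontal characters $\boldsymbol\eta=(\eta_{i,\pm})$, not all trivial and of size $Q^{O(1)}$, such that for each $r\ge 1$ the coefficient of $j^r$ in
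$$\sum_{i,\pm}\eta_{i,\pm}\Big(g'\Big(n_{i,\pm}+j\frac{\ell v_iv_{i\pm1}}{a_i}\Big)\Big)\tag{3.12}$$
is within $Q^{O(1)}H^{-r}$ of an integer. We then say that the hexagon *resonates* with $\boldsymbol\eta$.

There are $Q^{O(1)}$ choices of $\boldsymbol\eta$, with an exponent independent of $c_0$. As $c_0$ is small, (3.10) follows from the next claim.

*Claim. For large $x$ and each $\boldsymbol\eta$, the number of resonant hexagons has mean at most $P^{11/2}Q^7$ over $\sigma_1$.*

Suppose this fails along a subsequence, with $\boldsymbol\eta=\boldsymbol\eta(x)$. From here on, exponents of $L$ may depend on the exponent of $P$. Call a real number $\theta=\theta(x)$ *$r$-major* if $\|\ell'\theta\|\le L^{O(1)}x^{-r}$ for some $1\le\ell'\le L^{O(1)}$. Bounded-length combinations of $r$-major numbers, with rational coefficients of height $L^{O(1)}$, are $r$-major.

Consider the coefficients of $n^r$, $r\ge1$, in the polynomials $\eta_{i,\pm}(g'(n))$. Pass to a subsequence on which each of them is either $r$-major or is $r$-major along no subsequence. They cannot all be major. Otherwise, for a nontrivial $\eta_{i,\pm}$, the sequence $e(\eta_{i,\pm}(g'(n)))$ would be nearly constant on a progression of length $xL^{-O(1)}$, contrary to total equidistribution. Let $r$ be the highest degree with a non-major coefficient, and let $\theta_{i,\pm}$ be the twelve coefficients of that degree.

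The *shape* of a hexagon consists of its primes and the coordinates of its points in the basis of (3.8). There are at most $P^{13}$ shapes. Call a shape *popular* if it gives a resonant hexagon with probability at least $P^{-20}$. The other shapes contribute $O(1)$ to the mean.

Write the basis at $\sigma_1$ as $(U_1,V_1),(U_2,V_2)$. A given pair $(V_1,V_2)$ occurs with probability at most $L^{O(1)}N^{-2}$. To see this, note that the determinant condition fixes $(U_1,U_2)$ up to sign and an integer shear. It also forces $\max|V_i|\gg N/(AY)$. For the larger $|V_i|$, the number $\sigma_1$ then lies within $O((AY/N)^2)$ of $U_i/V_i$.

A popular shape therefore resonates for at least $N^2L^{-O(1)}$ pairs $(V_1,V_2)\in[-2N,2N]^2$. Consider the coefficient of $j^r$ in (3.12). The coefficients of degree above $r$ are major, and $HN^2$ is within a factor $L^{O(1)}$ of $x$. So there is one integer $1\le\ell'\le L^{O(1)}$ such that, for all these pairs,
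$$\Big\|\ell'\sum_{i,\pm}\theta_{i,\pm}\Big(\frac{\ell v_iv_{i\pm1}}{a_i}\Big)^r\Big\|\le L^{O(1)}H^{-r}.$$
Each $v_i$ is a linear form in $V_1,V_2$ determined by the shape. Let $\phi_i$ be its coefficient of $V_1$, that is, the first coordinate of $\mathbf z_i$. Fix a value of $V_2$ that occurs in at least $NL^{-O(1)}$ of the pairs. Apply Theorem 2.1(b) in $V_1$, in degree $2r$. It shows that
$$\sum_{i,\pm}\theta_{i,\pm}\,(\phi_i\phi_{i\pm1}/a_i)^r\quad\text{is $r$-major}.$$

Consequently the vectors $((\phi_i\phi_{i\pm1}/a_i)^r)_{i,\pm}$ of the popular shapes do not span $\mathbb Q^{12}$. If they did, Cramer's rule would make every $\theta_{i,\pm}$ major. All popular shapes thus satisfy one nontrivial relation
$$\sum_i\frac{\phi_i^r\big(c_{i,+}\phi_{i+1}^r+c_{i,-}\phi_{i-1}^r\big)}{a_i^r}=0.$$
Choose $i$ with $(c_{i,+},c_{i,-})\ne(0,0)$. The hexagons on which the $i$th numerator vanishes fall under (H2). For the others, fix the points. The differences $a_{i'}-a_1$ are then fixed and distinct. The left side is a nonzero rational function of $a_1$, so it has $O(1)$ zeros, and (H3) applies.

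The mean number of resonant hexagons is thus $\lesssim P^{11/2}Q^6$. This contradiction proves the claim and the lemma. ∎

### 3.6. Proof of Lemma 3.5

Fix $\mathfrak a,\mathfrak b$; there are $\lesssim1$ such pairs. For given $a,b$, there are $O(XYL^3)$ quadruples with $\Theta\ne0$. Restoring the terms with $p=q$ therefore costs $\lesssim XQ^3$.

Write $\Theta(\varrho)=\int\varrho^{i\tau_0}\,d\mu(\tau_0)$, where $\mu$ is the Fejér probability measure. The range $|\tau_0|>x^2$ has mass $O(1/x)$ and is negligible by Parseval's identity. By Cauchy–Schwarz, it suffices to show that, for $|\tau_0|\le x^2$,
$$\int_{\mathfrak M}\Big|\sum_{q,m,n}\overline{f(q)}\alpha_m\beta_n(qmn)^{i\tau_0}e\big(\theta q\mathfrak b(mn+h)\big)\Big|^2d\theta\lesssim PX/Q.$$

Cover $\mathfrak M$ by $O(Q^3)$ intervals of length at most $1/A$, each inside an arc with denominator $\ell\le Q$. On each interval, a Taylor expansion absorbs $e(\theta q\mathfrak bh)$ into the coefficient of $q$ at bounded cost. Split $q,m,n$ into classes mod $\ell$. The total loss is $O(Q^9)$. It remains to prove
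$$I:=\int_{|\theta|\le2^KQ/P}\Big|\sum_yc_ye(\theta y)\Big|^2d\theta\lesssim PXQ^{-10}.$$
Here $\sum c_yy^{i\tau}=PX\,\mathsf P(\tau)\mathsf A(\tau)\mathsf B(\tau)$. The three factors are the Dirichlet polynomials in $q$, $m$ and $n$, divided by $P$, $M$ and $N$, and their coefficients before division are bounded by $1$.

Gallagher's lemma, followed by the Parseval bound for short sums (as in the proof of [MR, Lemma 14]), gives
$$I\ll PX\int_{\mathbb R}|\mathsf P\mathsf A\mathsf B(\tau)|^2\min\big(1,(XQ/\tau)^2\big)\,d\tau.$$
The mean value theorem gives $\int_{-T}^T|\mathsf A\mathsf B|^2\ll(1+T/X)L^3$. This handles the range $|\tau|>T_0:=XQ^{14}$, and also the set on which $|\mathsf P|\le Q^{-6}$.

Let $\mathcal T$ be a $1$-separated subset of the remaining set, and put $k=\lceil\log T_0/\log P\rceil$. The discrete mean value theorem applied to $\mathsf P^k$ gives
$$|\mathcal T|\ll L(2kQ^{12})^k\le x^{14c_0}.$$
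By (3.1), one of $\mathsf A,\mathsf B$ is $O(L^{-B'})$ on $\mathcal T$, for every $B'$. By duality and (2.3), the other has sum of squares
$$\ll L+|\mathcal T|x^{-c(\delta)}\ll L$$
on $\mathcal T$, since $c_0$ is small. As $Q\le L^{O(1)}$, this gives the required bound. ∎

## 4. Applications to uniform distribution and ergodic theory

*Proof of Corollary B.* The sequence $e(g(n))$ is a nilsequence on the circle. Summing Theorem A over $b$ gives, uniformly in $f$,
$$\sum_{n\le x}(\Lambda(n)-\nu_w(n))f(n+h)e(g(n))=O(xw^{-c})+o(x).$$
Put $a(n)=\nu_w(n-h)e(g(n-h))$, with $\nu_w$ extended periodically. For distinct primes $p,q$, the product $a(pn)\overline{a(qn)}$ is a periodic sequence times a polynomial phase with an irrational non-constant coefficient. It has mean zero by Weyl's theorem. Theorem 1.2 shows that the sum involving $\nu_w$ is $o(x)$, uniformly in $f$.

Let $w\to\infty$ and use partial summation. The last assertion follows from Weyl's criterion, since $e(ka(n))\in\mathcal M$ for every real additive $a$ and every integer $k$. ∎

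*Proof of Corollary C.* Let $f$ be multiplicative and $z\ne0$. Let $\chi$ range over the compact dual of the discrete group generated by $z$ and the nonzero values of $f$, and put $\chi(0)=0$. Then $\chi\circ f\in\mathcal M$, and
$$\mathbf 1_{f(n)=z}=\int\chi(f(n))\overline{\chi(z)}\,d\chi.$$
Also $\mathbf 1_{f=0}=1-\mathbf 1_{f\ne0}$ is a difference of two elements of $\mathcal M$. Taking products, we see that $\mathbf 1_E$ is an integral of elements of $\mathcal M$ against a finite complex measure.

By the uniformity in Corollary B,
$$\sum_{p\le x}\mathbf 1_E(p+h)e(kg(p))=o(\pi(x))\qquad(k\ne0).$$
Weyl's criterion gives the first assertion. In a totally ergodic system, the spectral measure of a function of mean zero gives no mass to the rationals. The second assertion therefore follows from the case $g(n)=\theta n$ and dominated convergence. ∎

## 5. Applications to linear equations in primes

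We use the following results of Green, Tao and Ziegler [GT1, Propositions 6.4, 7.1 and 10.1; GTZ]. Let $w\to\infty$ sufficiently slowly with $N$. Up to negligible terms, functions bounded by a constant times $1+\Lambda_{W,b}$ have a pseudorandom majorant. Two statements hold for such functions.

1. If the $U^s[N]$ norm is at least $\delta$, then the function has correlation $\gg_{s,\delta}1$ with a nilsequence. Its Lipschitz norm is bounded, and its nilmanifold lies in a finite list depending only on $s$ and $\delta$.
2. An average of a product of such functions along pairwise non-parallel affine forms, over a convex body, is $o(1)$ if one factor has $U^s$ norm $o(1)$. Here $s$ depends only on the forms.

*Proof of Theorem D.* If the theorem fails, there is $\delta>0$ such that the norm exceeds $\delta$ for arbitrarily large $w$ and, for each such $w$, arbitrarily large $N$. Choose $N$ so large in terms of $w$ that statement 1 applies and the estimate of Theorem A holds for every nilmanifold in the finite list.

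We obtain a nilsequence $\psi$ that has correlation $\gg1$ with $(\Lambda_{W,b}(n)-1)f(Wn+b+h)$. The sequence $n\mapsto\psi((n-b)/W)$ is a nilsequence on the same nilmanifold. Theorem A, with $x=WN+b$, bounds the correlation by $O(w^{-c})$. This is a contradiction. ∎

*Proof of Theorem E.* Gowers uniformity passes to progressions of fixed modulus. Write
$$\Lambda_{W,b}(f_i-c_i)=(\Lambda_{W,b}-1)f_i-c_i(\Lambda_{W,b}-1)+(f_i-c_i),$$
with $f_i$ evaluated at $Wn+b+h_i$. Apply Theorem D to $f_i$ and to the constant function $1$. If $w\to\infty$ sufficiently slowly, the left side has Gowers norm $o(1)$, uniformly in $b$.

Split the sum in the theorem into residue classes mod $W$. Classes on which some $\ell_i$ is not coprime to $W$ are negligible. On each other class, statement 2 lets us replace the $f_i$ by the $c_i$, one at a time. The total error is $o(N^d\prod_{p\le w}\beta_p)=o(N^d)$. The remaining sum is evaluated by the theorem on linear equations in primes [GT1, GT3, GTZ]. ∎

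*Proof of Corollary F.* The function $\mathbf 1_{P^+(n)\le N^{1/u}}$ belongs to $\mathcal M$. Lachand [La] proved that $t$ pairwise non-parallel affine forms are simultaneously $N^{1/u}$-friable with asymptotic frequency $\rho(u)^t$. Applying this to the forms defining the Gowers norms shows that the hypothesis of Theorem E holds with $c_i=\rho(u)$. Take the forms $n_1$, $n_2$, $N-n_1-n_2$ and $h_i=-1$. The singular series is $\gg1$ for odd $N$, which gives part 1.

The Liouville function satisfies the hypothesis with $c_i=0$ [GT1, GT3, GTZ]. For part 2, take the forms $n+id$ with $0\le i<k$, expand the product of the factors $(1\pm\lambda(n+id+h))/2$, and apply Theorem E to each term. In both parts, prime powers and the variation of the logarithmic weights are negligible. ∎
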